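\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{notat}{Notation}
\newtheorem*{spthm}{Main Theorem}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}

\begin{document}
\title[Scattering between prescribed shapes]{Hyperbolic scattering between prescribed shapes in the Newtonian three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the scattering of three arbitrary masses in the plane. Given a positive energy, a nonzero angular momentum and a shape of the triangle at $t=-\infty$, we show that almost every shape is reached at $t=+\infty$ by a collision-free solution which is hyperbolic in both time directions. This follows from an explicit formula for the degree of the scattering map reduced by rotations. The degree counts certain broken geodesics of the shape sphere, and it is never zero. We compute it by letting the angular momentum tend to infinity.
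\end{abstract}
\maketitle

\section{\bf Introduction}

Let three positive masses move in the plane $\C$ according to Newton's equations
\begin{equation}\label{newton}
\ddot r_i=\sum_{j\ne i}\frac{m_j(r_j-r_i)}{|r_j-r_i|^3},\qquad i=1,2,3,
\end{equation}
with their center of mass at rest at the origin. A solution $x=(r_1,r_2,r_3)$ is {\sl hyperbolic} in the future, or in the past, if
$$
x(t)=t\,v_\pm+o(|t|),\qquad t\to\pm\infty,
$$
where $v_\pm$ is a configuration without collision. It is {\sl bi-hyperbolic} if both conditions hold. Our subject is the relation between $v_-$ and $v_+$.

In their work on minimizing parabolic motions [Ma-Ve1], Maderna and Venturelli raised two questions about hyperbolic motions. They later answered the first one as follows.

\begin{thm}[{[Ma-Ve2]}]
In the $N$-body problem in dimension at least two, there is a solution hyperbolic in the future with any given initial configuration and any given collision-free limit velocity.
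\end{thm}

\noindent
Polimeni and Terracini [Po-Te] gave a unified treatment of this result and of its parabolic and hyperbolic-parabolic analogues. The second question, due to Montgomery, asks which pairs of limit configurations are joined by a bi-hyperbolic solution. It is the last of the four problems of the book [Mon], in the form: does a scattered beam have a dense image?

Much less is known about it. Duignan, Moeckel, Montgomery and Yu [DMMY] used weakly deflected solutions to prove that, for generic $v_-$, the attainable $v_+$ form a set with nonempty interior. Moeckel [Moe] studied the isosceles subproblem, and Chen and Yu [Ch-Yu] found symmetric bi-hyperbolic solutions of restricted problems. For the planar strong force potentials $1/r^\alpha$, $\alpha\ge2$, Lie and Yu [Li-Yu] joined every pair by minimizing in a braid class. Their method uses that collisions have infinite action, which is false for Newton's potential.

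We answer the density question for the planar three-body problem reduced by rotations, for all masses and all nonzero angular momenta. The {\sl shape} $[x]$ of a configuration $x\neq0$ is its class under rotations and dilations. Shapes form a round sphere $\Sp$ of radius one, whose distance we call $d$. Three points $B_1,B_2,B_3$ of $\Sp$ represent the double collisions, and we set $\Sp^*=\Sp\setminus\{B_1,B_2,B_3\}$. A bi-hyperbolic solution {\sl joins} the shape $\sigma_-=[v_-]$ to the shape $\sigma_+=[v_+]$.

\begin{notat}
A word is a sequence $a_1\dots a_k$ of $k\ge0$ letters from $\{1,2,3\}$ with $a_j\ne a_{j+1}$. Given $\sigma_\pm\in\Sp^*$, its sides $d_0,\dots,d_k$ are the distances between consecutive points of the list $\sigma_-,B_{a_1},\dots,B_{a_k},\sigma_+$, and its length is $L=d_0+\dots+d_k$. The word is admissible if
$$
2\max_j d_j<L<2\pi .
$$
We write $\N(\sigma_-,\sigma_+)$ for the number of admissible words.
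\end{notat}

\begin{spthm}
Fix three positive masses, an energy $h>0$, an angular momentum $c\ne0$ and a shape $\sigma_-\in\Sp^*$. For every $\sigma_+$ in an open subset of $\Sp^*$ of full measure, there is a collision-free bi-hyperbolic solution of energy $h$ and angular momentum $c$ joining $\sigma_-$ to $\sigma_+$. Up to rotations and time translations, the number of these solutions is finite and at least $\N(\sigma_-,\sigma_+)\ge1$.

If double collisions are regularized, then every $\sigma_+\in\Sp^*$ outside finitely many circles is reached. These circles are centered at the points $B_a$ and do not depend on $h$ or $c$.
\end{spthm}

\noindent
For instance, $\N=6$ when the masses are equal and both triangles are nearly equilateral. No parameter is assumed to be small or large. Up to symmetries, the solutions with given $h$, $c$ and $\sigma_-$ form a two-parameter family, so one cannot expect to prescribe more than the two coordinates of $\sigma_+$. In particular we do not prescribe the angle by which the final triangle is rotated, and we do not decide whether the unreduced beam has a dense image. For the unreduced problem we obtain the following.

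\begin{cor}\label{interior}
For any masses, consider the pairs $(v_-,v_+)$ of configurations with moment of inertia one which are the limit velocities of a collision-free bi-hyperbolic solution. The interior of this subset of $S^3\times S^3$ projects onto an open dense subset of $\Sp\times\Sp$.
\end{cor}

The Main Theorem comes from the fact that the reduced scattering map has degree $\N(\sigma_-,\sigma_+)$ over $\sigma_+$. This is Theorem \ref{degree}, stated in Section \ref{setting}. In Section \ref{billiards} we show that admissible words exist, and that they classify the motions of three free particles with elastic collisions which join the two shapes. In Section \ref{proper} we prove that the degree is well defined and independent of $c>0$. In Section \ref{shadow} we compute it for large $c$: each free motion is followed by exactly one solution, there are no other solutions, and all of them count with the same sign. Section \ref{angle} contains the proof of Corollary \ref{interior}. The estimates on close encounters are collected in the Appendix.

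Several ingredients have a history. The use of a degree in potential scattering goes back to Knauf [Kn]. The free motions are the point billiards of F\'ejoz, Knauf and Montgomery [FKM], who introduced them as a model for positive energy $N$-body motions and showed that their length functional has a positive Hessian. Shadowing theorems for collision chains are due to Bolotin and MacKay [Bo-Ma] and to Bolotin [Bo]. We need chains with infinite ends, a converse statement and an orientation, so we give direct proofs. Finally, the inequalities which define admissible words are those of the existence theorem for spherical cyclic polygons, see [KSS].

Our argument needs the absence of triple collisions, and it leaves two cases open.

\smallskip\noindent
{\bf Question 1.} Is almost every pair of shapes joined with zero angular momentum?

\smallskip\noindent
{\bf Question 2.} Is almost every pair of shapes of $N\ge4$ bodies joined by some bi-hyperbolic solution?

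\section{\bf Scattering setting}\label{setting}

The configuration space $\X=\{x\in\C^3:\sum m_ir_i=0\}$ has complex dimension two. It carries the Hermitian product $\langle x,x'\rangle=\sum m_ir_i\overline{r_i'}$, the scalar product $x\cdot x'={\rm Re}\langle x,x'\rangle$ and the associated norm. The dot also denotes the Euclidean product of $\C$. The sphere $\Sp$ is the complex projective line of $\X$, with
$$
\cos\frac{d([x],[x'])}2=\frac{|\langle x,x'\rangle|}{\|x\|\,\|x'\|}.
$$
For each letter $a$ we use normalized Jacobi coordinates $x=(y_a,z_a)$. They are unitary coordinates, given by real combinations of the $r_i$, and $z_a$ is proportional to the relative position of the two bodies other than $a$. We omit the index when it is clear. We put $\Delta_a=\{z_a=0\}$, whose shape is $B_a$, and $\Delta=\Delta_1\cup\Delta_2\cup\Delta_3$. Equations (\ref{newton}) become $\ddot x=\nabla U(x)$, where
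$$
U=\sum_a\frac{\mu_a}{|z_a|},\qquad \mu_a>0 .
$$
We also write $V_a=U-\mu_a/|z_a|$. The energy is $h=\frac12\|\dot x\|^2-U$ and the angular momentum is $c=ix\cdot\dot x$.

The scaling $\lambda x(\lambda^{-3/2}t)$ divides $h$ by $\lambda$ and preserves shapes. Complex conjugation changes the sign of $c$ and acts on $\Sp$ as an isometry fixing each $B_a$. We therefore assume $h=1/2$ and $c>0$. The moment of inertia $I=\|x\|^2$ then satisfies the Lagrange--Jacobi identity
\begin{equation}\label{LJ}
\ddot I=2+2U .
\end{equation}

We recall the regularization of double collisions ([LC], and [Si-Mo], Chapter I). Near $\Delta_a\setminus\{0\}$, the canonical change $z=\zeta^2$, $\dot z=\varpi/(2\bar\zeta)$ and the time change $dt=|\zeta|^2ds$ turn the flow into that of the analytic Hamiltonian
\begin{equation}\label{LC}
\tfrac18|\varpi|^2+|\zeta|^2\left(\tfrac12|\dot y|^2-V_a-\tfrac12\right)-\mu_a
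\end{equation}
on its zero level. We add the states with $\zeta=0$ to the energy level, identifying $(\zeta,\varpi)$ with $(-\zeta,-\varpi)$, and obtain an analytic manifold $M$. By Sundman's theorem, a regularized solution with $c\ne0$ exists for all $t\in\R$, and its collisions are double and isolated. A regularized solution with $h=1/2$ and $c>0$ will be called a {\sl motion}. Its state at a non-collision time depends analytically on its state at any other such time. The functions $\dot y$, $z\cdot\dot z$ and $\dot I$ are continuous at a collision.

To observe a motion from far away we replace it by $\eps x(t/\eps)$, which solves
\begin{equation}\label{eq-eps}
\ddot x=\eps\nabla U(x).
\end{equation}
The next proposition is due to Chazy [Cha], see also [DMMY]. We recall the proof because we use it up to $\eps=0$.

\begin{prop}\label{chazy}
Let $\eps\ge0$. A solution of (\ref{eq-eps}) which is hyperbolic in the past satisfies, as $t\to-\infty$,
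\begin{equation}\label{expansion}
x(t)=tv+\eps\log|t|\,\nabla U(v)+b+q(t),\qquad \|q\|+\|t\dot q\|=O\Big(\frac{\log|t|}{|t|}\Big).
\end{equation}
Every pair $(v,b)\in(\X\setminus\Delta)\times\X$ occurs for exactly one solution. Locally in $(\eps,v,b)$, this solution is defined on a fixed half-line and is analytic in the parameters, and the estimate holds uniformly for $q$ and its derivatives with respect to the parameters. The map from $(v,b)$ to the state at a given time is a local diffeomorphism.
\end{prop}

\begin{proof}
A hyperbolic solution has $\ddot x=O(t^{-2})$, hence $x=tv+O(\log|t|)$ and $\nabla U(x)-\nabla U(tv)=O(|t|^{-3}\log|t|)$. Two integrations give (\ref{expansion}), with
$$
q(t)=\eps\int_{-\infty}^t(t-s)\big[\nabla U(x(s))-\nabla U(sv)\big]\,ds .
$$
As a function of $q(s)$, the bracket has Lipschitz constant $O(|s|^{-3})$. For large $T$ the right-hand side is thus a contraction of the unit ball of the bounded continuous functions on $(-\infty,-T]$. This remains true for nearby values of the complexified parameters, which gives analyticity and the estimates on derivatives. If a variation of $(v,b)$ produces the zero Jacobi field, it vanishes by (\ref{expansion}). This proves the last assertion.
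\end{proof}

We call $(v,b)$ the {\sl past data}. By the inverse function theorem, hyperbolicity in the past is an open condition on $\eps$ and the state, and the data are analytic functions of them. The same holds in the future, where $x=tv_+-\eps\log t\,\nabla U(v_+)+b_++o(1)$. If a motion has past data $(v,b)$, then $\eps x(t/\eps)$ has past data
\begin{equation}\label{rescaled}
\big(v,\ \eps b+\eps\log(1/\eps)\nabla U(v)\big).
\end{equation}

Since $iv\cdot\nabla U(v)=0$, formula (\ref{expansion}) gives $c=ib\cdot v$. A time translation adds a real multiple of $v$ to $b$. Fix a unit vector $v$ with $[v]=\sigma_-\in\Sp^*$, and let $v^\perp$ be its Hermitian orthogonal line. Up to rotations and time translations, the motions with past shape $\sigma_-$ and angular momentum $c$ are in bijection with the data
$$
(v,\ \beta-icv),\qquad\beta\in v^\perp .
$$

\begin{defi}
Let $\Omega_{v,c}\subset v^\perp$ be the open set of those $\beta$ whose motion is hyperbolic in the future. The reduced scattering map is $f_{v,c}:\Omega_{v,c}\to\Sp^*$, $f_{v,c}(\beta)=[v_+]$.
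\end{defi}

This map is real analytic in $(v,c,\beta)$. We orient $v^\perp$ and $\Sp$ by their complex structures.

Let $\W\subset\Sp^*\times\Sp^*$ be the set of pairs for which some word satisfies $L=2\pi$ or $L=2\max d_j$. In both cases $L\le2\pi$, so only finitely many words are involved. Hence $\W$ is closed, and $\N$ is locally constant on its complement. When $\sigma_-$ is fixed and $k\geq1$, each equation $L=2\pi$ or $L=2d_j$ determines $d(B_{a_k},\sigma_+)$. The empty word gives only $\sigma_+=\sigma_-$, which the one-letter words give too. So the slice of $\W$ at $\sigma_-$ lies in finitely many circles centered at the $B_a$, some of which may be points.

\begin{thm}\label{degree}
If $([v],\sigma_+)\in(\Sp^*\times\Sp^*)\setminus\W$ and $c>0$, then $f_{v,c}^{-1}(\sigma_+)$ is compact and the Brouwer degree is
$$
\deg(f_{v,c},\sigma_+)=\N([v],\sigma_+).
$$
\end{thm}

\section{\bf Construction of the billiard trajectories}\label{billiards}

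Throughout this section $(\sigma_-,\sigma_+)$ is a pair in $(\Sp^*\times\Sp^*)\setminus\W$.

\begin{lem}\label{positive}
We have $\N(\sigma_-,\sigma_+)\ge1$.
\end{lem}

\begin{proof}
Call a word unbalanced if $L<2\max d_j$. The empty word is unbalanced. Unbalanced words have $L<2\pi$, so they are finite in number. Take one with the largest number of letters, and let $P,Q$ be the ends of its longest side. Some $B_a$ differs from both $P$ and $Q$, and we insert it between them. Since $L-d(P,Q)<d(P,Q)$, the new word has length
$$
L'<d(P,Q)+d(P,B_a)+d(B_a,Q)\le2\pi ,
$$
the last inequality being the bound on the perimeter of a spherical triangle. By maximality the new word is not unbalanced. As the pair is not in $\W$, it is admissible.
\end{proof}

Let $R_a(\vt)$ be the unitary map $(y_a,z_a)\mapsto(y_a,e^{i\vt}z_a)$. It describes an elastic collision which turns the relative velocity by the angle $\vt$.

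\begin{defi}
A billiard with word $a_1\dots a_k$ is a path $X:\R\to\X$, together with times $-\infty=t_0<t_1<\dots<t_k<t_{k+1}=+\infty$ and angles $\vt_1,\dots,\vt_k\in\R/2\pi\Z$, such that $X(t)=b_j+tv_j$ between $t_j$ and $t_{j+1}$, and
$$
X(t_j)\in\Delta_{a_j},\qquad (b_j,v_j)=(R_jb_{j-1},R_jv_{j-1}),\qquad R_j=R_{a_j}(\vt_j),
$$
for $1\le j\le k$. We require $\|b_0\|=\|v_0\|=1$, $b_0\cdot v_0=0$ and $v_0,v_k\notin\Delta$. The billiard joins $[v_0]$ to $[v_k]$.
\end{defi}

The angular momentum $\kappa\in[-1,1]$ of a billiard is given by $\langle v_j,b_j\rangle=i\kappa$, for any $j$.

\begin{prop}\label{classif}
No billiard with $\kappa=0$ joins $\sigma_-$ to $\sigma_+$. Fix a unit vector $v_0$ with shape $\sigma_-$. A word belongs to a billiard with $\kappa>0$, initial velocity $v_0$ and final shape $\sigma_+$ if and only if it is admissible. This billiard is unique, and it has $k\ge2$ and $\kappa<1$.
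\end{prop}

\begin{proof}
Consider a billiard with $\kappa\ge0$ joining the two shapes. Put $t=-\cot\phi$, let $0=\phi_0<\dots<\phi_{k+1}=\pi$ correspond to the $t_j$, and let $\psi_j=\phi_{j+1}-\phi_j$. On the $j$-th piece we have
\begin{equation}\label{arc}
X/\|X\|=b_j\sin\phi-v_j\cos\phi .
\end{equation}
Let $e_j$ be the value of this vector at $\phi_j$, so that $e_0=-v_0$ and $e_{k+1}=v_k$. Then
\begin{equation}\label{gram}
\langle e_{j+1},e_j\rangle=g_j:=\cos\psi_j+i\kappa\sin\psi_j .
\end{equation}
Taking moduli and writing $\rho=\sqrt{1-\kappa^2}$, we get
\begin{equation}\label{cyclic}
\sin(d_j/2)=\rho\sin\psi_j,\qquad \psi_j>0,\qquad \psi_0+\dots+\psi_k=\pi .
\end{equation}
These are the equations of a polygon with sides $d_j$ inscribed in a circle of $\Sp$ of Euclidean radius $\rho$.

Suppose $\kappa=0$. If all $\psi_j\le\pi/2$, then $d_j=2\psi_j$ and $L=2\pi$. Otherwise exactly one $\psi_j$ exceeds $\pi/2$, and $d_j=2\pi-2\psi_j$ is the sum of the other sides. In both cases the pair is in $\W$. The same conclusion holds for any $\kappa$ if $k=0$, which gives $d_0=0$, or if $k=1$, which gives $d_0=d_1$. So $\kappa>0$ and $k\ge2$. Then all $d_j>0$, and hence $\kappa<1$. Note also that no word with $k\le1$ is admissible.

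We now solve (\ref{cyclic}) with $0<\rho<1$ for a word with $k\ge2$. Let $d_m$ be a longest side. For $j\ne m$ we have $\psi_j\le\pi/2$, since otherwise $\psi_m<\pi-\psi_j<\pi/2$ and $d_m<d_j$. With $\psi=\psi_m$ and $s_j=\sin(d_j/2)/\sin(d_m/2)\in(0,1]$, the system is therefore equivalent to
$$
F(\psi):=\psi-\pi+\sum_{j\ne m}\arcsin(s_j\sin\psi)=0,\qquad \frac{d_m}2<\psi<\pi-\frac{d_m}2 .
$$
The function $F$ is concave on $[0,\pi]$, with $F(0)<0=F(\pi)$. It is strictly concave unless all $s_j=1$, and in that case it equals $(k-1)(\pi-\psi)$ near $\pi$. So $F$ has at most one zero in $(0,\pi)$, and it is negative before this zero and positive after it. Since
$$
F(d_m/2)=L/2-\pi,\qquad F(\pi-d_m/2)=L/2-d_m,
$$
a solution exists exactly for admissible words, and it is unique.

Given this solution, $g_j$ has modulus $\cos(d_j/2)\ne0$. So (\ref{gram}) determines successively the unit vectors $e_1,\dots,e_{k+1}$ with the prescribed shapes. Then (\ref{arc}), written at $\phi_j$ and $\phi_{j+1}$, determines $b_j$ and $v_j$. By (\ref{gram}) they are unit vectors with $\langle v_j,b_j\rangle=i\kappa$, and so they form a basis of $\X$ over $\C$. The complex linear map which sends $(b_{j-1},v_{j-1})$ to $(b_j,v_j)$ is unitary and fixes $e_j\in\Delta_{a_j}$. It is thus of the form $R_{a_j}(\vt_j)$, and we have constructed the billiard.
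\end{proof}

We call the pair $(\sigma_-,\sigma_+)\notin\W$ {\sl regular} if no angle $\vt_j$ of any of these $\N(\sigma_-,\sigma_+)$ billiards belongs to $\pi\Z$.

\begin{lem}\label{regular}
Regular pairs form an open dense subset of $\Sp^*\times\Sp^*$. For a regular pair, each of these billiards meets $\Delta$ only at its times $t_1,\dots,t_k$.
\end{lem}

\begin{proof}
First let $1<j<k$. Each $\Delta_a$ is spanned by a real vector, and after a rotation we may assume that $e_j$ is real. By (\ref{gram}), $e_{j+1}$ is $g_j$ times a real vector and $e_{j-1}$ is $\bar g_{j-1}$ times a real vector. Let $z=z_{a_j}$. The relative velocities $z(v_j)$ and $z(v_{j-1})$ are nonzero real multiples of $z(e_{j+1})$ and $z(e_{j-1})$. So $e^{i\vt_j}$ is a real multiple of $g_jg_{j-1}$, whose imaginary part is $\kappa\sin(\psi_{j-1}+\psi_j)\ne0$. Hence $\vt_j\notin\pi\Z$.

The angles depend continuously on the pair, in the open set where the word is admissible. Applying $R_{a_1}(\alpha)$ to the first piece of the billiard turns $\sigma_-$ around $B_{a_1}$ and replaces $\vt_1$ by $\vt_1-\alpha$. So the condition $\vt_1\in\pi\Z$ defines a relatively closed set with empty interior. The same is true for $\vt_k$, and the first assertion follows.

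No piece of a billiard with $0<\kappa<1$ lies in a line $\Delta_a$. A further meeting with $\Delta$ could thus be inserted in the word, with angle zero. The result would be a billiard with the same ends, and the pair would not be regular.
\end{proof}

\section{\bf Properness of the scattering map}\label{proper}

A sequence of bi-hyperbolic motions can degenerate in two ways: two bodies may fail to separate in the limit, or the parameter $b$ may tend to infinity. We exclude the first possibility and show that the second leads to a billiard. Let
$$
E_a=\tfrac12|\dot z_a|^2-\frac{\mu_a}{|z_a|}=\tfrac12-\tfrac12|\dot y_a|^2+V_a
$$
be the internal energy of a pair. The letter $C$ denotes constants which may change from line to line.

\begin{lem}\label{trap}
For every compact $K\subset\Sp^*$ there are arbitrarily small $\delta>0$ with the following property. Let $x$ be a motion which is hyperbolic in the future, with $[v_+]\in K$. At any time when
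$$
\dot I\ge0,\qquad \|x\|\ge\delta^{-3},\qquad |z_a|\le\delta\|x\|,
$$
we have $E_a\ge\delta^2$.
\end{lem}

\begin{proof}
Choose $\delta_0>0$ so that the three cones $|z_a|\le\delta_0\|x\|$ meet pairwise only at $0$ and contain no configuration with shape in $K$. In the cone of index $a$ we have $0<V_a\le C/\|x\|$ and $\|\nabla V_a\|\le C/\|x\|^2$.

Suppose that the conclusion fails at $t=0$, and let $R=\|x(0)\|$. By (\ref{LJ}), $\|x(t)\|^2\ge R^2+t^2$ for $t\ge0$. As long as $x$ stays in the cone, the equation $\ddot y=\nabla_yV_a$ gives $|\dot y(t)-\dot y(0)|\le C/R\le C\delta^3$. Since $|\dot y(0)|^2>1-2\delta^2$, we get $E_a(t)\le C\delta^2$. Therefore $|\dot z|\le C\delta$ whenever $|z|\ge\delta R$, because $\delta R\ge\delta^{-2}$. It follows that
$$
|z(t)|\le\delta R+C\delta t\le C\delta\|x(t)\| .
$$
If $C\delta<\delta_0$, the motion never leaves the cone. This contradicts $[v_+]\in K$.
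\end{proof}

\begin{lem}\label{closed}
Let $x_n$ be motions which are hyperbolic in the future, with final shapes in a compact set $K\subset\Sp^*$. If their states at some time converge to the state of a motion $x$, then $x$ is hyperbolic in the future.
\end{lem}

\begin{proof}
Take the origin of time at the minimum of $r=\|x\|$, so that $r\ge t$. Let $\delta$ be given by Lemma \ref{trap}, and let $\mathcal C_a$ be the cone $|z_a|\le\delta\|x\|/2$. Passing to the limit, we see that $E_a\ge\delta^2$ whenever $t$ is large and $x(t)\in\mathcal C_a$.

By (\ref{LJ}), the function $r^2(1-\dot r^2)=I-\dot I^2/4$ has derivative $-U\dot I\le0$ for $t\ge0$. Hence $\liminf\dot r\ge1$, and
$$
\|\dot x-x/r\|^2=2+2U-2\dot r\le2U+o(1),\qquad t\to+\infty .
$$
On the boundary of $\mathcal C_a$ we have $U\le C/r$. If $x(t)$ were on this boundary for arbitrarily large $t$, we would have $|\dot z_a|=\delta/2+o(1)$ at those times, which contradicts $E_a\geq\delta^2$. So $x$ eventually stays inside one cone or outside all three.

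In the first case
$$
\frac{d^2}{dt^2}|z|^2=4E_a+\frac{2\mu_a}{|z|}+2z\cdot\nabla_zV_a\ge4\delta^2-o(1),
$$
so $|z|\ge\delta t$ for large $t$. Then $U\to0$ and $r\le(1+o(1))t$, which is incompatible with $|z|\le\delta r/2$. In the second case $\ddot x=O(t^{-2})$. The velocity then converges to a unit vector which is not interior to any $\mathcal C_a$, and $x$ is hyperbolic.
\end{proof}

We describe a close encounter by its osculating hyperbola. Fix a letter $a$, and let
$$
p=(\tau,y,u,w,\vt)\in\R\times\C^3\times\R/2\pi\Z,\qquad y\ne0,\quad w\ne0,\quad\vt\notin\pi\Z .
$$
The Kepler problem $\ddot z=-\eps\mu_az/|z|^3$ has a unique hyperbola with incoming velocity $w$ and outgoing velocity $e^{i\vt}w$. We say that a solution of (\ref{eq-eps}) has {\sl elements} $p$ if, at time $\tau$, we have $(y_a,\dot y_a)=(y,u)$ and $(z_a,\dot z_a)$ is the pericenter state of this hyperbola. We also attach to $p$ the broken line
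\begin{equation}\label{broken}
X_p(t)=\begin{cases}(y+(t-\tau)u,\ (t-\tau)w),&t\le\tau,\\ (y+(t-\tau)u,\ (t-\tau)e^{i\vt}w),&t\ge\tau.\end{cases}
\end{equation}
Near a time $t_j$ with $\vt_j\notin\pi\Z$, a billiard coincides with $X_{p}$ for a unique $p=p_j^*$. We write $w_j$ for the corresponding relative velocity.

\begin{prop}\label{limit}
Let $x_n$ be bi-hyperbolic motions with past data $(v^n,b^n)$ and angular momenta $c_n$, where $b^n\cdot v^n=0$, $v^n\to v\notin\Delta$ and $\|b^n\|\to\infty$. Suppose that their final shapes tend to $\sigma_+\in\Sp^*$, and let $\eps_n\|b^n\|\to1$. Then a subsequence of $X_n(t)=\eps_nx_n(t/\eps_n)$ converges, with its velocities and away from the times $t_j$, to a billiard with
$$
v_0=v,\qquad b_0=\lim\eps_nb^n,\qquad[v_k]=\sigma_+,\qquad\kappa=\lim\eps_nc_n .
$$
If $\vt_j\notin\pi\Z$, then along this subsequence $X_n$ has elements converging to $p_j^*$.
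\end{prop}

\begin{proof}
We may assume $\eps_nb^n\to b_0$. By (\ref{rescaled}) and Proposition \ref{chazy}, $X_n$ converges to $b_0+tv$ on a negative half-line. We continue by induction. Suppose that the states of $X_n$ converge, at some time, to a non-collision state of the line $b_j+tv_j$. The convergence persists until the line meets $\Delta$. If it does so, the meeting point is not $0$, because $\|b_j+tv_j\|^2=1+t^2$, and the relative velocity of the colliding pair is not zero. Lemma \ref{inward} of the Appendix then provides a subsequence, the next piece of the billiard and the assertion on the elements.

Two consecutive meetings occur on different lines $\Delta_a$. By (\ref{arc}), the angle $\phi\in(0,\pi)$ increases between them by at least $\frac12\min_{a\ne a'}d(B_a,B_{a'})$. So the process stops with a half-line $b_k+tv_k$ which does not meet $\Delta$.

Suppose $v_k\in\Delta_a$, and fix a large $t$. For large $n$ the motion $x_n$ satisfies the three hypotheses of Lemma \ref{trap} at time $t/\eps_n$, while its energy $E_a$ at that time tends to $0$. This is impossible. Hence $v_k\notin\Delta$, and by Proposition \ref{chazy} the final velocities of $x_n$ tend to $v_k$.
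\end{proof}

\begin{prop}\label{prop-proper}
Let $\mathcal P$ be the set of triples $(v,\sigma_+,c)$ with $\|v\|=1$, $c>0$ and $([v],\sigma_+)\in(\Sp^*\times\Sp^*)\setminus\W$. The projection of the set $\{(v,\sigma_+,c,\beta):f_{v,c}(\beta)=\sigma_+\}$ is proper over $\mathcal P$. Consequently $\deg(f_{v,c},\sigma_+)$ is defined and locally constant on $\mathcal P$.
\end{prop}

\begin{proof}
Take a sequence in this set whose projection converges in $\mathcal P$. If $\beta_n$ were unbounded, Proposition \ref{limit} would give a billiard with $\kappa=0$, which Proposition \ref{classif} excludes. So a subsequence of $\beta_n$ converges. The limit motion is bi-hyperbolic by Lemma \ref{closed}, and it has the required final shape by continuity. The last assertion is the homotopy invariance of the degree.
\end{proof}

To pass from motions to classical solutions, we need to know that collisions are exceptional in each individual beam.

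\begin{lem}\label{null}
For every unit vector $v\notin\Delta$ and every $c>0$, the set of $\beta\in v^\perp$ whose motion has a collision has measure zero.
\end{lem}

\begin{proof}
Let $\Lambda\subset M$ be the union of the orbits with past data $(e^{i\alpha}v,e^{i\alpha}b)$, where $\alpha\in\R$ and $ib\cdot v=c$. It is an analytic submanifold of dimension four by Proposition \ref{chazy}. It is closed by Lemma \ref{closed}, applied after reversing time and conjugating. It is also Lagrangian. Indeed, the Jacobi fields obtained by varying $b$ are bounded as $t\to-\infty$, with derivatives tending to zero, so their Wronskians vanish. Their Wronskian with the rotation field $ix$ is, up to sign, the variation of $c$, which is zero.

Near a collision state of $\Lambda$, the flow of (\ref{LC}) is transverse to the hypersurface $\zeta\cdot\varpi=0$. Let $Y$ be a small connected piece of the intersection of $\Lambda$ with this hypersurface. The collision states in $Y$ are the zeros of the analytic function $\zeta$. Countably many such pieces contain all the collision states of $\Lambda$. So it suffices to show that $\zeta$ does not vanish identically on $Y$.

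Suppose that it does. Along $Y$, consider the vector field which rotates $\varpi$ and fixes $(y,\dot y,\zeta)$. It is symplectically orthogonal to $TY$, because $d\zeta=0$ on $TY$. It is symplectically orthogonal to the flow, because it preserves (\ref{LC}). Since $\Lambda$ is Lagrangian, this field is tangent to $\Lambda$, and hence to $Y$. So $\Lambda$ contains an arc of a closed curve of $M$ of the form
$$
\Gamma(\alpha)=(y,\dot y,0,e^{i\alpha}\varpi),\qquad0\le\alpha\le\pi .
$$
As $\Lambda$ is closed and analytic, it contains all of $\Gamma$.

Now move $\Gamma$ backwards along the flow. After a short time we get a collision-free loop along which $z_a=\zeta^2$ winds once around $0$, while the two other coordinates $z_{a'}$ have winding number zero. After a long time, $x/t$ is uniformly close to a loop in the circle $\{e^{i\alpha}v\}$, so the three winding numbers are equal. But their parities are invariant under homotopy in $M$: the collision states form a submanifold of codimension two, around which $\zeta^2$ winds twice. This is a contradiction.
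\end{proof}

It remains to compute the degree for one value of $c$.

\begin{thm}\label{large}
Let $([v],\sigma_+)$ be a regular pair. For all sufficiently large $c$, the set $f_{v,c}^{-1}(\sigma_+)$ has exactly $\N([v],\sigma_+)$ points. The corresponding motions are collision-free, and $\det Df_{v,c}>0$ at each of these points.
\end{thm}

We postpone the proof to Section \ref{shadow} and first draw the conclusions.

\begin{proof}[Proof of Theorem \ref{degree}]
By Proposition \ref{prop-proper} the preimage is compact, and both sides of the formula are locally constant on $\mathcal P$. In particular they do not depend on $c$. They agree at regular pairs by Theorem \ref{large}, and these pairs are dense by Lemma \ref{regular}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $[v]=\sigma_-$, and let $O\subset\Sp^*$ be the complement of the slice of $\W$ at $\sigma_-$. By Theorem \ref{degree} and Lemma \ref{positive}, every point of $O$ is a value of $f_{v,c}$. This is the assertion on regularized solutions.

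The points of $\Omega_{v,c}$ which are critical for $f_{v,c}$, or whose motion has a collision, form a relatively closed set. Its image has measure zero, by Sard's theorem and Lemma \ref{null}. The image meets $O$ in a relatively closed set, because $f_{v,c}$ is proper over $O$. Removing it from $O$ leaves an open set of full measure. A point $\sigma_+$ of this set has finitely many preimages, all collision-free, and their number counted with signs is $\N(\sigma_-,\sigma_+)$.
\end{proof}

\section{\bf Proof of Theorem \ref{large}}\label{shadow}

Fix one of the billiards $X$ of the regular pair, with $v_0=v$ and $b_0=\beta^*-i\kappa v$, where $\beta^*\in v^\perp$. Choose times $T_0<t_1<T_1<\dots<t_k<T_k$ and put $\eps=\kappa/c$. We look for a solution of (\ref{eq-eps}) near $X$ by matching arcs at the times $T_j$.

For $\beta$ near $\beta^*$, take the motion with parameter $\beta/\eps$ and angular momentum $c$, rescale it by $\eps$, and let $\Phi^+_{0,\eps}(\beta)$ be its state at time $T_0$. For $p$ near $p_j^*$, let $\Phi^-_{j,\eps}(p)$ and $\Phi^+_{j,\eps}(p)$ be the states at times $T_{j-1}$ and $T_j$ of the solution with elements $p$. Let $\Sigma_\eps$ send a state near that of $X$ at time $T_k$ to the final shape of its solution, read in a holomorphic chart centered at $\sigma_+$. For $\eps=0$ we define these maps by means of straight lines and of the broken lines (\ref{broken}). Set
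\begin{multline*}
G_\eps(p_1,\dots,p_k,\beta)=\big(\Phi^-_{1,\eps}(p_1)-\Phi^+_{0,\eps}(\beta),\ \Phi^-_{2,\eps}(p_2)-\Phi^+_{1,\eps}(p_1),\ \dots,\\
\Phi^-_{k,\eps}(p_k)-\Phi^+_{k-1,\eps}(p_{k-1}),\ \Sigma_\eps(\Phi^+_{k,\eps}(p_k))\big).
\end{multline*}
This is a map between spaces of real dimension $8k+2$, and $G_0$ vanishes at $P^*=(p_1^*,\dots,p_k^*,\beta^*)$. A zero of $G_\eps$ near $P^*$ gives a collision-free motion with $f_{v,c}(\beta/\eps)=\sigma_+$. By Lemma \ref{regular}, Proposition \ref{chazy}, formula (\ref{rescaled}) and Lemma \ref{outward} of the Appendix,
\begin{equation}\label{C1}
G_\eps\to G_0\quad\text{in }C^1\text{ on a neighborhood of }P^* .
\end{equation}

We need both the invertibility of $DG_0(P^*)$ and a sign, and we get them from a linear model. Denote variations by hats. For $s\ge0$, let $J^\pm_{j,s}$ be the linear map obtained from $D\Phi^\pm_{j,0}(p_j^*)$ by adding to the position coordinate $z$ the term $is\hat\vt\,w_j$ for the sign $-$, and the term $is\hat\vt\,e^{i\vt_j}w_j$ for the sign $+$. These terms imitate the dependence of the impact parameter on the deflection. Let $\mathcal G_s$ be the matrix $DG_0(P^*)$ with each $D\Phi^\pm_{j,0}$, $j\ge1$, replaced by $J^\pm_{j,s}$.

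\begin{prop}\label{model}
The matrix $\mathcal G_s$ is invertible for every $s\ge0$. For $s>0$, its determinant has the sign of $\prod_j\det J^-_{j,s}$.
\end{prop}

\begin{proof}
We identify a variation of the state of a straight line with the affine function of $t$ which it generates. Put $\nu=(0,iw_j)$. Differentiating (\ref{broken}), we find that $\xi^\pm=J^\pm_{j,s}\hat p$ are given by
\begin{align*}
\xi^-(t)&=\big(\hat y-\hat\tau u+(t-t_j)\hat u,\ -\hat\tau w_j+(t-t_j)\hat w\big)+s\hat\vt\,\nu,\\
\xi^+(t)&=R_j\big(\xi^-(t)+\hat\vt\,(t-t_j)\nu\big).
\end{align*}
The map $\hat p\mapsto(\xi^-,\hat\vt)$ is an isomorphism onto the hyperplane $\nu\cdot\xi^-(t_j)=s\|\nu\|^2\hat\vt$.

We unfold the billiard by applying $(R_j\cdots R_1)^{-1}$ to its $j$-th piece, and we put $\nu_j=(R_{j-1}\cdots R_1)^{-1}(0,iw_j)$. The variations annihilated by the first $k$ blocks of $\mathcal G_s$ then correspond bijectively to the vectors $(\hat\beta,\hat\vt_1,\dots,\hat\vt_k)$ for which the function
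$$
\eta(t)=\hat\beta+\sum_j\hat\vt_j\max(t-t_j,0)\,\nu_j
$$
satisfies
\begin{equation}\label{lens}
\nu_j\cdot\eta(t_j)=s\|\nu_j\|^2\hat\vt_j,\qquad j=1,\dots,k .
\end{equation}
Up to a complex linear isomorphism, the last block of $\mathcal G_s$ takes the value $Q\dot\eta(+\infty)$, where $Q$ is the orthogonal projection onto $v^\perp$.

Let $\Pi$ be the real plane spanned by $b_0$ and $v$, and let $\Pi'$ be its real orthogonal complement. Since $\langle v,b_0\rangle=i\kappa\ne0$, we have
\begin{equation}\label{transv}
\Pi\cap v^\perp=0,\qquad \Pi'\cap\C v=0 .
\end{equation}
The vector $\nu_j$ satisfies $\nu_j\cdot v=0$ and $\langle\nu_j,b_0+t_jv\rangle=0$, so it lies in $\Pi'$. If $\nu_1$ and $\nu_2$ were proportional, they would be Hermitian orthogonal to both $b_0$ and $v$. This is impossible, because $\kappa<1$. Thus the $\nu_j$ span $\Pi'$.

Consider an element of the kernel of $\mathcal G_s$. By (\ref{transv}), $\dot\eta(+\infty)=0$. So $\eta\cdot\dot\eta$ vanishes for large $|t|$. Adding up its variation and its jumps, and using (\ref{lens}), we get
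$$
0=\int_\R\|\dot\eta\|^2dt+s\sum_j\|\nu_j\|^2\hat\vt_j^2 .
$$
Hence $\eta$ is constant and all $\hat\vt_j$ vanish. Now (\ref{lens}) gives $\hat\beta\in\Pi$, and $\hat\beta=0$ by (\ref{transv}). This proves invertibility.

For $s>0$, equations (\ref{lens}) determine the $\hat\vt_j$ successively from $\hat\beta$. Let $S_s\hat\beta=\sum\hat\vt_jQ\nu_j$. The upper left $8k\times8k$ part of $\mathcal G_s$ is block triangular, and $S_s$ is its Schur complement. Up to a positive factor, therefore,
$$
\det\mathcal G_s=\det S_s\prod_j\det J^-_{j,s}.
$$
In particular $\det S_s$ never vanishes. As $s\to+\infty$,
$$
sS_s\hat\beta\to\sum_j\frac{Q\nu_j\cdot\hat\beta}{\|\nu_j\|^2}\,Q\nu_j ,
$$
which is a positive definite map because the $Q\nu_j$ span $v^\perp$ over $\R$. So $\det S_s>0$ for all $s>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
By (\ref{C1}) and the invertibility of $\mathcal G_0=DG_0(P^*)$, for small $\eps$ the map $G_\eps$ has exactly one zero $P_\eps$ in a fixed neighborhood of $P^*$, and $P_\eps\to P^*$. The same block computation gives, up to a positive factor,
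$$
\det DG_\eps(P_\eps)=\det Df_{v,c}\prod_j\det D\Phi^-_{j,\eps}.
$$
For small positive $\eps$ and $s$, both $\det DG_\eps(P_\eps)$ and $\det\mathcal G_s$ have the sign of $\det\mathcal G_0$. By Lemma \ref{sign} of the Appendix, $\det D\Phi^-_{j,\eps}$ has the sign of $\det J^-_{j,s}$. Proposition \ref{model} now gives $\det Df_{v,c}>0$.

For large $c$ we have thus attached one preimage of $\sigma_+$ to each admissible word. Different words give different preimages, since the motions rescaled by $1/\|b\|$ converge to different paths.

Finally, let $c_n\to+\infty$ and $f_{v,c_n}(\beta_n)=\sigma_+$. The vectors $b^n=\beta_n-ic_nv$ tend to infinity. Along a subsequence, $c_n/\|b^n\|$ has a limit $\kappa$, which is positive by Propositions \ref{limit} and \ref{classif}. We apply Proposition \ref{limit} with $\eps_n=\kappa/c_n$. The limit is one of the billiards above, and the elements of the rescaled motions, together with $\eps_n\beta_n$, form zeros of $G_{\eps_n}$ which converge to its point $P^*$. For large $n$ these zeros equal $P_{\eps_n}$. Hence there are no other preimages when $c$ is large.
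\end{proof}

\section{\bf Proof of Corollary \ref{interior}}\label{angle}

Take a regular pair and one of its billiards, and set
$$
\gamma=\sum_{j=1}^k\frac{2\mu_{a_j}}{|w_j|}-U(v_0)-U(v_k).
$$
If we apply $R_{a_1}(\alpha)$ to the first piece, only the term $U(v_0)$ changes. Writing $v_0=(y,z)$, we see that $U(y,e^{i\alpha}z)$ is a strictly convex function of ${\rm Re}(e^{i\alpha}z\bar y)$. Moreover $z\bar y\ne0$, since $0<d_0<\pi$. So there is a dense set of regular pairs having a billiard with $\gamma\ne0$, and we fix one of them.

For large $c$, let $x_c$ be the motion attached to this billiard in Section \ref{shadow}. It depends smoothly on $c$, and its final velocity is $v_+=e^{i\theta(c)}v_k$. Suppose that $\theta'(c)\ne0$ for some $c$. Since $Df_{v,c}$ is invertible, the map $(v,c,\beta)\mapsto(v,v_+)$ is then a local diffeomorphism, and our pair of shapes is the projection of an interior point. It therefore suffices to show that $\theta$ is not constant.

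Assume that it is. By Proposition \ref{chazy}, the Jacobi field $\xi=\partial_cx_c$ tends to $\partial_cb_\pm$ as $t\to\pm\infty$, and $t\dot\xi\to0$. The scaling symmetry gives a second Jacobi field $\chi=x_c-\frac32t\dot x_c$. The constant $\dot\chi\cdot\xi-\chi\cdot\dot\xi$ has the limits $-\frac12v_\pm\cdot\partial_cb_\pm$. Since $v_-\cdot b_-=0$, it follows that $v_+\cdot b_+$ does not depend on $c$.

On the other hand, the expansions of $x_c$ give
$$
x_c\cdot\dot x_c=t\pm U(v_\pm)(1+\log|t|)+v_\pm\cdot b_\pm+o(1),\qquad t\to\pm\infty .
$$
We integrate (\ref{LJ}) and put $X_\eps(t)=\eps x_c(t/\eps)$, with $\eps=\kappa/c$. This yields
$$
v_+\cdot b_+=\lim_{T\to+\infty}\Big[\int_{-\eps T}^{\eps T}U(X_\eps)\,dt-\big(U(v_0)+U(v_k)\big)(1+\log T)\Big].
$$
By Proposition \ref{chazy}, the part of the integral outside $[T_0,T_k]$ equals $(U(v_0)+U(v_k))\log(\eps T)+O(1)$, uniformly in $\eps$. By Lemma \ref{outward} and the properties (\ref{hyperbola}) of the Kepler hyperbola, the interval $[T_{j-1},T_j]$ contributes $(2\mu_{a_j}/|w_j|+o(1))\log(1/\eps)$. Hence
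$$
v_+\cdot b_+=(\gamma+o(1))\log(1/\eps),\qquad c\to+\infty ,
$$
which is not constant. This contradiction proves the corollary. \qed

\section*{\bf Appendix: Some estimates for the perturbed Kepler problem}

We fix a letter $a$ and omit it. Equation (\ref{eq-eps}) reads
$$
\ddot y=\eps\nabla_yV,\qquad\ddot z=-\eps\mu\frac z{|z|^3}+\eps\nabla_zV,
$$
where $V$ is smooth near $\Delta_a\setminus\{0\}$. We use the energy, the angular momentum and the Laplace vector of the pair,
$$
E=\tfrac12|\dot z|^2-\frac{\eps\mu}{|z|},\qquad\ell=iz\cdot\dot z,\qquad A=-i\ell\dot z-\eps\mu\frac z{|z|}.
$$
They are continuous at regularized collisions, and
\begin{equation}\label{drift}
\dot\ell=\eps\,(iz\cdot\nabla_zV),\qquad\dot A=-i\dot\ell\dot z-i\eps\ell\,\nabla_zV .
\end{equation}
On the Kepler hyperbola with limit velocities $w$ and $e^{i\vt}w$, their values are
\begin{equation}\label{ruth}
E=\tfrac12|w|^2,\qquad\ell=\frac{\eps\mu}{|w|}\cot\frac\vt2,\qquad A=\Big(\frac{\eps\mu}{|w|}-i\ell\Big)w .
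\end{equation}

\begin{lem}\label{inward}
Let $X_n$ be motions rescaled by $\eps_n\to0^+$. Suppose that, on an open interval with right end $t_*$, they converge with their velocities to the line $(y_*+(t-t_*)u,(t-t_*)w)$, where $y_*\ne0$ and $w\ne0$. Then there are an angle $\vt$ and a subsequence which converges in the same sense, on an open interval with left end $t_*$, to $(y_*+(t-t_*)u,(t-t_*)e^{i\vt}w)$. If $\vt\notin\pi\Z$, the subsequence can be chosen so that $X_n$ has elements $p_n\to(t_*,y_*,u,w,\vt)$.
\end{lem}

\begin{proof}
Choose a small $\bar t>0$, so that $V$ is smooth on the closed ball of radius $10\bar t$ about $(y_*,0)$. We follow $X_n$ on $[t_*-\bar t,t_*+\bar t\,]$. While it stays in the ball, $\dot y\to u$ and $\ell\to0$ uniformly, and conservation of energy gives $E\to\frac12|w|^2$ uniformly. So for large $n$ we have $|\dot z|\le2$ wherever $|z|\ge\bar t$. This gives $|z|\le6\bar t$ and $|y-y_*|\le2\bar t$, and the solution stays in the ball on the whole interval.

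The function $P=|z|^2$ satisfies, for large $n$,
\begin{align*}
\ddot P&=4E+2\eps_n\mu/|z|+O(\eps_n)\ge|w|^2,\\
\tfrac14\dot P^2&=2EP+2\eps_n\mu|z|-\ell^2=|w|^2P+o(1).
\end{align*}
These functions are thus convex and uniformly Lipschitz. Any limit of them is strictly convex, solves $\dot P^2=4|w|^2P$ almost everywhere, and vanishes at $t_*$. So $P\to|w|^2(t-t_*)^2$ uniformly, and $P$ has its minimum at a time $\tau_n\to t_*$.

Along a subsequence, $z(t_*+\bar t\,)\to\bar t e^{i\vt}w$ for some $\vt$. The identity $\dot z\bar z=\frac12\dot P+i\ell$ then gives $\dot z(t_*+\bar t\,)\to e^{i\vt}w$. The first assertion follows by continuous dependence on this state.

Suppose now $\vt\notin\pi\Z$. Since $|z||\dot z|$ is bounded, (\ref{drift}) shows that $\ell/\eps_n$ and $A/\eps_n$ are uniformly Lipschitz. If $\ell/\eps_n$ were unbounded, then along a subsequence $A/\ell$ would have the same limit at the two ends of the interval. But these limits are $-iw$ and $-ie^{i\vt}w$. So $\ell/\eps_n$ and $A/\eps_n$ are bounded, and we may assume that they converge uniformly. Let $\ell_*$ and $A_*$ be the values of their limits at $t_*$. Approaching $t_*$ from each side, we find
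$$
A_*=\Big(\frac\mu{|w|}-i\ell_*\Big)w=-\Big(\frac\mu{|w|}+i\ell_*\Big)e^{i\vt}w ,
$$
so $\ell_*=\mu|w|^{-1}\cot(\vt/2)\ne0$. At time $\tau_n$ we have $E>0$, $\ell\ne0$ and $z\cdot\dot z=0$, so the pair is at the pericenter of a Kepler hyperbola. By (\ref{ruth}), the parameters of this hyperbola tend to $(w,\vt)$.
\end{proof}

Let $Z(s)=Z(s;w,\vt)$ be the hyperbola for $\eps=1$, with its pericenter at $s=0$. Write $w_-=w$ and $w_+=e^{i\vt}w$, and let $\partial$ be a first derivative with respect to $y$, $u$, $w$ or $\vt$. Locally uniformly in $w\ne0$ and $\vt\notin\pi\Z$, we have
\begin{equation}\label{hyperbola}
\begin{gathered}
|Z(s)|\ge C^{-1}(1+|s|),\qquad|\partial Z(s)|\le C(1+|s|),\\
Z'(s)\to w_\pm,\qquad\partial Z'(s)\to\partial w_\pm\qquad(s\to\pm\infty).
\end{gathered}
\end{equation}
This follows from the explicit solution, or from the proof of Proposition \ref{chazy} applied to the Kepler problem.

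\begin{lem}\label{outward}
Let $p^*$ be elements with time $\tau^*\in(T^-,T^+)$, and suppose that on $[T^-,T^+]$ the broken line $X_{p^*}$ meets $\Delta$ only at $\tau^*$. For $p$ near $p^*$ and small $\eps>0$, the solution $x$ with elements $p$ is collision-free on $[T^-,T^+]$, and
$$
x(\tau+t)=\big(y+tu,\ \eps Z(t/\eps)\big)+O(\eps t^2).
$$
Its states $\Phi^\pm_\eps(p)$ at the times $T^\pm$ converge to the states $\Phi_0^\pm(p)$ of $X_p$, in $C^1$ with respect to $p$.
\end{lem}

\begin{proof}
We measure time from $\tau$ and consider $t\ge0$, the other side being similar. Let $x^0(t)=(y+tu,\eps Z(t/\eps))$. By (\ref{hyperbola}), $x^0$ converges uniformly to the broken line. For $t$ away from $0$, the same holds for $\dot x^0$, $\partial x^0$ and $\partial\dot x^0$ and the corresponding derivatives of the broken line. Moreover $|z^0|\ge C^{-1}(\eps+t)$.

The difference $q=x-x^0$ has zero initial state. As long as $\|q\|$ is less than a small fixed multiple of $\eps+t$, we have
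\begin{equation}\label{gronwall}
\|\ddot q\|\le\frac{C\eps}{(\eps+t)^3}\|q\|+C\eps .
\end{equation}
So $m(t)=\max_{[0,t]}\|\dot q\|$ satisfies
$$
m(t)\le C\eps t+C\int_0^t\frac{\eps\,m(s)}{(\eps+s)^2}\,ds .
$$
Since $\int_0^\infty\eps(\eps+s)^{-2}ds=1$, Gronwall's lemma gives $\|\dot q\|\le C\eps t$ and $\|q\|\le C\eps t^2$. For small $\eps$ these bounds therefore hold on the whole interval.

We now differentiate the equation of $q$. The function $\partial q$ has zero initial state, and
$$
\|\partial\ddot q\|\le\frac{C\eps}{(\eps+t)^3}\|\partial q\|+\frac{C\eps}{(\eps+t)^4}\|q\|\,|\partial z^0|+C\eps .
$$
The middle term is at most $C\eps$, because $|\partial z^0|\le C(\eps+t)$. So $\partial q$ satisfies (\ref{gronwall}) and obeys the same bounds as $q$. Finally $\partial_\tau\Phi^\pm_\eps=-(\dot x,\ddot x)(T^\pm)$, which converges to $-(\dot X_p(T^\pm),0)=\partial_\tau\Phi^\pm_0$.
\end{proof}

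\begin{lem}\label{sign}
In the situation of Lemma \ref{outward}, let $J_s^-$ be obtained from $D\Phi_0^-(p^*)$ by adding $is\hat\vt w$ to the position coordinate $z$. For $s>0$, small $\eps>0$ and $p$ near $p^*$, the determinants of $J_s^-$ and $D\Phi_\eps^-(p)$ are nonzero and have the same sign.
\end{lem}

\begin{proof}
We replace the variable $\vt$ by $\ell$, using (\ref{ruth}). This reverses the orientation, since $\partial\ell/\partial\vt<0$.

For $0\le\lambda\le\eps\mu$, consider the system $\ddot y=0$, $\ddot z=-\lambda z/|z|^3$, and call its vector field $F_\lambda$. Let $\Psi_\lambda(y,u,w,\ell)$ be the pericenter state of its orbit with incoming velocity $w$ and angular momentum $\ell\ne0$. Explicitly,
$$
z=\frac{\ell^2A}{|A|(\lambda+|A|)},\qquad\dot z=\frac{i\ell z}{|z|^2},\qquad A=\Big(\frac\lambda{|w|}-i\ell\Big)w .
$$
The parameters can be recovered smoothly from the state. So $\Psi_\lambda$ is a local parametrization of the hypersurface $z\cdot\dot z=0$, and it depends smoothly on $\lambda$. The field $F_\lambda$ crosses this hypersurface positively, because the derivative of $z\cdot\dot z$ along it is $|w|^2+\lambda/|z|$. Hence $\det(-F_\lambda,D\Psi_\lambda)$ is nonzero, and its sign does not depend on $\lambda$.

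The vector field $F$ of (\ref{eq-eps}) also crosses positively at $\Psi_{\eps\mu}$, since it only adds the small term $\eps z\cdot\nabla_zV$. As its flow preserves volume, the Jacobian of $\Phi^-_\eps$ in the variables $(\tau,y,u,w,\ell)$ equals $\det(-F,D\Psi_{\eps\mu})$. It thus has the sign of $\det(-F_0,D\Psi_0)$. The latter is the Jacobian of the map which gives the state at time $T^-$ of the line
$$
\big(y+(t-\tau)u,\ (t-\tau)w-i\ell w/|w|^2\big).
$$
This map is a local diffeomorphism for all $w\neq 0$ and all $\ell\in\R$, so its Jacobian has constant sign. The map $J^-_s$ is its derivative at $\ell=0$, composed with the substitution $\hat\ell=-s|w|^2\hat\vt$. This substitution also reverses the orientation, and the lemma follows.
\end{proof}

\section*{\bf References}
\begingroup
\setlength{\parindent}{0pt}\setlength{\parskip}{1mm}

[Bo] S. Bolotin, {\it Degenerate billiards in celestial mechanics}, Regul. Chaotic Dyn. 22, 27--53 (2017).

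[Bo-Ma] S. Bolotin, R. MacKay, {\it Periodic and chaotic trajectories of the second species for the $n$-centre problem}, Celestial Mech. Dynam. Astronom. 77, 49--75 (2000).

[Cha] J. Chazy, {\it Sur l'allure du mouvement dans le probl\`eme des trois corps quand le temps cro\^it ind\'efiniment}, Ann. Sci. \'Ecole Norm. Sup. 39, 29--130 (1922).

[Ch-Yu] K.-C. Chen, G. Yu, {\it Marchal-type lemmas for the restricted $(N+1)$-body problem with their applications}, arXiv:2610.22849 (2026).

[DMMY] N. Duignan, R. Moeckel, R. Montgomery, G. Yu, {\it Chazy-type asymptotics and hyperbolic scattering for the $n$-body problem}, Arch. Ration. Mech. Anal. 238, 255--297 (2020).

[FKM] J. F\'ejoz, A. Knauf, R. Montgomery, {\it Lagrangian relations and linear point billiards}, Nonlinearity 30, 1326--1355 (2017).

[Kn] A. Knauf, {\it Qualitative aspects of classical potential scattering}, Regul. Chaotic Dyn. 4, 3--22 (1999).

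[KSS] H. Kou\v{r}imsk\'a, L. Skuppin, B. Springborn, {\it A variational principle for cyclic polygons with prescribed edge lengths}, arXiv:1506.08069 (2015).

[LC] T. Levi-Civita, {\it Sur la r\'egularisation du probl\`eme des trois corps}, Acta Math. 42, 99--144 (1920).

[Li-Yu] J. Lie, G. Yu, {\it Hyperbolic scattering in the planar $n$-body problem with homogeneous strong force potentials}, arXiv:2611.02781 (2026).

[Ma-Ve1] E. Maderna, A. Venturelli, {\it Globally minimizing parabolic motions in the Newtonian $N$-body problem}, Arch. Ration. Mech. Anal. 194, 283--313 (2009).

[Ma-Ve2] E. Maderna, A. Venturelli, {\it Viscosity solutions and hyperbolic motions: a new PDE method for the $N$-body problem}, Ann. of Math. 192, 499--550 (2020).

[Moe] R. Moeckel, {\it Scattering in the positive energy isosceles three-body problem}, arXiv:2602.17506 (2026).

[Mon] R. Montgomery, {\it Four Open Questions for the $N$-Body Problem}, Cambridge University Press (2024).

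[Po-Te] D. Polimeni, S. Terracini, {\it On the existence of minimal expansive solutions to the $N$-body problem}, Invent. Math. 238, 585--635 (2024).

[Si-Mo] C. L. Siegel, J. Moser, {\it Lectures on Celestial Mechanics}, Springer (1971).

\endgroup
\end{document}
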